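\documentclass[reqno,11pt]{article}
\usepackage{a4wide,bm,amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{{\rm M}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{{\rm d}}
\renewcommand{\div}{{\rm div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\fsm}{{\rm Test}(\X)}
\newcommand{\vsm}{{\rm TestV}(\X)}
\newcommand{\Rm}{\bm{\mathcal R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
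\newcommand{\bH}{\mathbf H}
\newcommand{\av}[1]{[\![#1]\!]}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\ct}{ct}

\title{Sectional curvature bounds on $\RCD(K,\infty)$ spaces\\ and the Alexandrov condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an $\RCD(K,\infty)$ space has curvature at least $\kappa$ in the sense of Alexandrov if and only if Gigli's distributional sectional curvature is at least $\kappa$.

This was known for $\RCD(\kappa(n-1),n)$ spaces with reference measure $\mathcal H^n$. Here the measure is arbitrary, $K$ and $\kappa$ are unrelated, and the space need not be finite dimensional or locally compact.

\bigskip
\centerline{\bf R\'esum\'e}
\medskip

Nous d\'emontrons qu'un espace $\RCD(K,\infty)$ est \`a courbure minor\'ee par $\kappa$ au sens d'Alexandrov exactement lorsque sa courbure sectionnelle distributionnelle est minor\'ee par $\kappa$. Aucune hypoth\`ese de non-effondrement, de dimension finie ou de compacit\'e locale n'est requise.
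\end{abstract}

\tableofcontents

\section{Introduction}

Using the calculus of \cite{Gigli18}, Gigli defined in \cite{Gigli19} a Riemann curvature tensor on any $\RCD(K,\infty)$ space: to test vector fields $X,Y,Z,W\in\vsm$ it associates a linear functional $\Rm(X,Y,Z,W)$ on the space $\fsm$ of test functions. He conjectured that lower bounds on the resulting sectional curvature single out the Alexandrov spaces among the $\RCD$ ones. His precise formulation \cite[Conjecture 1.1]{Gigli19} concerns $\RCD(\kappa(n-1),n)$ spaces with reference measure $\mathcal H^n$, and it has recently been proved for all $n\geq2$ in \cite{OAI1}, with the help of the companion paper \cite{OAI2}. See also \cite{EKOV} for an earlier result on $C^1$ Riemannian metrics.

Both conditions, however, make sense on every $\RCD(K,\infty)$ space, for instance on collapsed Ricci limit spaces, on weighted spaces and on infinite dimensional ones. The purpose of this paper is to show that they are always equivalent.

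\begin{theorem}\label{thm:main}
Let $K,\kappa\in\R$ and let $(\X,\sfd,\mm)$ be an $\RCD(K,\infty)$ space with ${\rm supp}(\mm)=\X$. Then the following are equivalent:
\begin{itemize}
\item[i)] $(\X,\sfd)$ has curvature at least $\kappa$ in the sense of Alexandrov.
\item[ii)] For all $X,Y\in\vsm$ and all non-negative $f\in\fsm$,
\begin{equation}\label{eq:sec}
\Rm(X,Y,Y,X)(f)\geq\kappa\int f|X\wedge Y|^2\,\d\mm .
\end{equation}
\end{itemize}
\end{theorem}

Here $|X\wedge Y|^2=|X|^2|Y|^2-\la X,Y\ra^2$. The space $\X$ is a complete length space, and $(i)$ means that the comparison angles in the model plane of curvature $\kappa$ satisfy
\begin{equation}\label{eq:four}
\tilde\measuredangle(p;x,y)+\tilde\measuredangle(p;y,z)+\tilde\measuredangle(p;z,x)\leq2\pi
\end{equation}
for all quadruples in a neighbourhood of each point. By the globalization theorem (\cite{BGP}, \cite[Chapter 8]{AKP}), \eqref{eq:four} then holds whenever the three angles are defined.

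\bigskip

Let us comment on the proof. Its general scheme is that of \cite{OAI1}. For $(i)\Rightarrow(ii)$ one expands a comparison inequality along short gradient flows and removes a quadratic error by localization. For $(ii)\Rightarrow(i)$ one passes from an index inequality to a weak Hessian bound for distance functions, and from this to comparison along geodesics. The last passage is made by a change of measure, as in \cite{OAI2} (see \cite{Ketterer,Han} for earlier uses of this idea). The other steps are carried out in \cite{OAI1} with finite dimensional tools, such as compactly supported test cut-off functions, heat kernel estimates and, above all, frames along geodesics built from the structure theory of non-collapsed spaces. None of these is available here, and we use the following instead.
\begin{itemize}
\item[-] The Hopf--Lax semigroup is differentiable at time $0$ in the strong topology of $W^{1,2}$ (Lemma \ref{le:hl}). This suffices for the fourth order expansion needed in $(i)\Rightarrow(ii)$.
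\item[-] We get the index inequality from an elliptic approximation of the eikonal equation, in the spirit of Evans--Gangbo \cite{EG}. The density is a monotone function of the modulus of the gradient, and this gives a sign to the worst error term (Proposition \ref{prop:index}).
\item[-] The index inequality has to be tested with almost parallel vector fields. Parallel transport was constructed in \cite{CGP} on non-collapsed spaces. We obtain the fields we need by duality, from a dimension-free uniqueness result for the adjoint equation (Proposition \ref{prop:uniq}). Its proof applies a commutator estimate of the kind used in \cite{AT} to rapidly oscillating functions.
\end{itemize}

\section{Lower sectional curvature bounds on $\RCD(K,\infty)$ spaces}

\subsection{Calculus tools}

We use freely the theory of $\RCD$ spaces and the calculus rules of \cite{AGS14,Savare,Gigli18}, including locality of gradients and covariant derivatives and the Sobolev-to-Lipschitz property. From now on $(\X,\sfd,\mm)$ is as in Theorem \ref{thm:main}; in particular it is complete and separable and bounded sets have finite measure. We may assume $K<0$. Integrals are taken with respect to $\mm$ unless otherwise stated, $Xf:=\la X,\nabla f\ra$, tensors carry the Hilbert--Schmidt norm, and the constant $C$ may change from line to line.

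The heat flow $P_t$ preserves mass and satisfies $|\nabla P_tf|\leq \ee^{-Kt}P_t|\nabla f|$ and $\Lip(P_tf)\leq C(1+t^{-1/2})\|f\|_\infty$. By the latter bound and the spectral theorem, $J_h:=(1-h^2\Delta)^{-1}$ satisfies
\begin{equation}\label{eq:res}
\|J_hf\|_q+h\|\nabla J_hf\|_q\leq C\|f\|_q\qquad\text{for }q\in\{2,\infty\},\ h\in(0,1].
\end{equation}
Recall that $\fsm$ consists of the bounded Lipschitz $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$, and $\vsm$ of the finite sums $\sum f_i\nabla g_i$ with $f_i,g_i\in\fsm$. We shall also use
\begin{align*}
\cT&:=\{f\in\fsm:\Delta f\in L^\infty\},&
\cD&:=\{u\in\R+D(\Delta):u\text{ bounded and Lipschitz}\},\\
\cA&:=(\R+W^{1,2})\cap L^\infty,&
\cV&:=\Big\{\sum_{i=1}^na_i\nabla u_i:a_i\in\cA,\ u_i\in\cD\Big\}.
\end{align*}
Both $\cT$ and $\cA$ are algebras, and $\cT$ is stable under composition with smooth functions vanishing at $0$. If $X,Y\in\cV$, then $|X|\in L^2\cap L^\infty$, $|\nabla X|,\div X\in L^2$ and $\la X,Y\ra\in\cA$. Written out, the definition in \cite{Gigli19} reads
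\begin{equation}\label{eq:R}
\begin{split}
\Rm(X,Y,Z,W)(f)=\int&\la\nabla_XZ,\div(fY)W+f\nabla_YW\ra\\
&-\la\nabla_YZ,\div(fX)W+f\nabla_XW\ra-f\la\nabla_{[X,Y]}Z,W\ra .
\end{split}
\end{equation}
By \cite[Proposition 2.7]{Gigli19}, $\Rm$ has the usual symmetries and is linear over $\fsm$ in each entry. We also recall Bochner's inequality: for $u,\sigma\in\fsm$ with $\sigma\geq0$,
\begin{equation}\label{eq:boch}
\int\sigma\big(|\Hess u|^2+K|\nabla u|^2\big)\leq\int\Delta u\,\div(\sigma\nabla u)-\tfrac12\la\nabla\sigma,\nabla|\nabla u|^2\ra .
\end{equation}

Formula \eqref{eq:R} makes sense for fields in $\cV$ and $f\in\cA$. \emph{The symmetries, the linearity over functions and, if it holds, inequality \eqref{eq:sec} extend to these classes, and \eqref{eq:boch} extends to non-negative $\sigma\in\cA$.} Indeed, mollification by the heat flow approximates elements of $\cD$, up to constants, by equi-Lipschitz elements of $\cT$ in the graph norm of $\Delta$, so that Hessians converge in $L^2$. It also approximates elements of $W^{1,2}\cap L^\infty$ boundedly and in $W^{1,2}$, preserving positivity. Constants are handled by cut-off functions whose Lipschitz constants tend to $0$. In each case the integrals converge by dominated convergence.

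For $W\in\cV$ and $\sigma\in\cA$ put $\div(\sigma W\otimes W):=\div(\sigma W)W+\sigma\nabla_WW$. The \emph{weak Hessian} of $U$ is
\[
\bH U(W)(\sigma):=-\int\la\nabla U,\div(\sigma W\otimes W)\ra .
\]
It is defined if $U\in\cA$, or if $U$ is Lipschitz and $\sigma$ has bounded support. For $U\in\cD$ it equals $\int\sigma\Hess U(W,W)$.

If $\eta\in\cD$ and $\Delta\eta\in L^\infty$, then $v=\nabla\eta$ has a unique regular Lagrangian flow $(F_t)_{t\in\R}$, see \cite{AT,GR}. It satisfies $F_t\circ F_s=F_{t+s}$ a.e.\ and $\ee^{-C|t|}\mm\leq(F_t)_*\mm\leq\ee^{C|t|}\mm$, and almost all its trajectories have speed $|v|$. Composition with $F_t$ is a strongly continuous group on $L^1$ and on $L^2$, and $g\circ F_t-g=\int_0^t(vg)\circ F_s\,\d s$ for $g\in W^{1,2}$.

For a bounded Lipschitz function $U$ we write $\Delta U\leq C$ if $-\int\la\nabla U,\nabla\xi\ra\leq C\int\xi$ for all Lipschitz $\xi\geq0$ with bounded support. If $U\in\cA$, this extends to all non-negative $\xi\in W^{1,2}\cap L^1$. As usual for supersolutions, the condition is stable under taking the minimum of two functions. We need the following form of a classical observation \cite{BM}.

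\begin{lemma}\label{le:conv}
Let $U_n$ be uniformly bounded and equi-Lipschitz, with $\Delta U_n\leq C$ and $U_n\to U$ pointwise. Then $\Delta U\leq C$ and $|\nabla(U_n-U)|\to0$ in $L^2$ on bounded sets.
\end{lemma}
\begin{proof}
The gradients converge weakly on bounded sets, whence the first claim. Let $T_n$ be the truncation of $U_n-U$ at the levels $\pm s$, and let $\xi\geq0$ be Lipschitz with bounded support. Testing with $\xi(s-T_n)$ gives $\int\xi\la\nabla U_n,\nabla T_n\ra\leq C_\xi s$, while $\int\xi\la\nabla U,\nabla T_n\ra\to0$. Since $\int_{\{|U_n-U|\geq s\}}\xi\to0$, we get $\limsup_n\int\xi|\nabla(U_n-U)|^2\leq C_\xi s$ for every $s>0$.
\end{proof}

Let $Q_t\zeta(x):=\inf_y\{\zeta(y)+\sfd^2(x,y)/2t\}$ be the Hopf--Lax semigroup.

\begin{lemma}\label{le:hl}
Let $\zeta\in\cT$, $e:=\frac12|\nabla\zeta|^2$ and $r_t:=Q_t\zeta-\zeta$. Then $\Delta Q_t\zeta\leq C$ for $t$ in any bounded interval,
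\begin{equation}\label{eq:hj}
r_t=-\frac12\int_0^t|\nabla Q_s\zeta|^2\,\d s\qquad\mm\text{-a.e.},
\end{equation}
and $r_t/t\to-e$ strongly in $W^{1,2}$ as $t\downarrow0$.
\end{lemma}
\begin{proof}
The functions $\varphi_t=\varphi^\eps_t:=-2\eps\log P_{\eps t}(\ee^{-\zeta/2\eps})$ solve $\partial_t\varphi=\eps\Delta\varphi-\frac12|\nabla\varphi|^2$, and they form a curve which is $C^1$ in $L^2$ and continuous in $D(\Delta)$. It is proved in \cite[Theorem 1.1 and Section 3]{GTT} that $\Lip(\varphi^\eps_t)\leq C$ and $\Delta\varphi_t^\eps\leq C$, uniformly for bounded $t$ and $\eps$, and that $\varphi_t^\eps\to Q_t\zeta$ pointwise as $\eps\downarrow0$. Thus the first two claims follow from Lemma \ref{le:conv}.

Put $r:=\varphi_t-\zeta$, so that $\partial_tr=\eps\Delta\varphi-e-\la\nabla\zeta,\nabla r\ra-\frac12|\nabla r|^2$. From
$\int\Delta r\la\nabla\zeta,\nabla r\ra=\int\frac12\Delta\zeta|\nabla r|^2-\Hess\zeta(\nabla r,\nabla r)$ we obtain
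\[
\frac{\d}{\d t}\frac12\|\nabla r\|_2^2=-\int\Delta r\,\partial_tr\leq\int\Big(\tfrac12\Delta\varphi|\nabla r|^2-\la\nabla r,\nabla e\ra-\Hess\zeta(\nabla r,\nabla r)\Big)+\frac\eps4\|\Delta\zeta\|_2^2 .
\]
Apply Gronwall's lemma to $(\|\nabla r\|_2^2+\eps)^{1/2}$ and let $\eps\downarrow0$, using Lemma \ref{le:conv} again:
\[
\|\nabla r_t\|_2\leq\ee^{Ct}\int_0^t\Big(\|\nabla e\|_2+\big\||\Hess\zeta|\,|\nabla r_s|\big\|_2\Big)\d s .
\]
Since $|\nabla r_s|\leq C$, this gives first $\|\nabla r_t\|_2=O(t)$ and then, by dominated convergence, $\limsup_{t\downarrow0}\|\nabla r_t/t\|_2\leq\|\nabla e\|_2$. By \eqref{eq:hj} we have $r_t/t\to-e$ in $L^2$, and the last claim follows.
\end{proof}

\subsection{From the Alexandrov condition to the sectional bound}

We first prove \eqref{eq:sec} for gradients and up to an error.

\begin{proposition}\label{prop:err}
Assume $(i)$. Let $v_i=\nabla\eta_i$ with $\eta_i\in\cT$, $i=1,2$, and let $\rho\in\cA$ be non-negative. Then, with a universal constant $C$,
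\begin{equation}\label{eq:err}
\Rm(v_1,v_2,v_2,v_1)(\rho)\geq\kappa\int\rho|v_1\wedge v_2|^2-C\int\rho\,(|v_1|^2+|v_2|^2)(|\nabla v_1|^2+|\nabla v_2|^2).
\end{equation}
\end{proposition}
\begin{proof}
By approximation we can take $\rho$ Lipschitz with bounded support. Put $\eta_3:=-\eta_1-\eta_2$ and $v_3:=\nabla\eta_3$, let $F^i$ be the flow of $v_i$, and set
\[
\ell_i(p):=\sfd(p,F^i_tp),\qquad d_{ij}(p):=\sfd(F^i_tp,F^j_tp),\qquad\theta_{ij}(p):=\tilde\measuredangle(p;F_t^ip,F_t^jp),
\]
with $\theta_{ij}:=0$ if $\ell_i\ell_j=0$. All these distances are $O(t)$, uniformly in $p$.

\emph{Step 1: the comparison inequality.} By \eqref{eq:four} the $\theta_{ij}$ can be increased within $[0,\pi]$ to the angles between three planar vectors. Hence $\sum_i\ell_i^2+2\sum_{i<j}\ell_i\ell_j\cos\theta_{ij}\geq0$. The law of cosines gives $d_{ij}^2=\ell_i^2+\ell_j^2-2\ell_i\ell_j\cos\theta_{ij}-\frac\kappa3\ell_i^2\ell_j^2\sin^2\theta_{ij}+O(t^6)$, so that
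\begin{equation}\label{eq:lp}
\sum_{i<j}\Big(d_{ij}^2+\frac\kappa3\ell_i^2\ell_j^2\sin^2\theta_{ij}\Big)\leq3\sum_i\ell_i^2+O(t^6)
\end{equation}
(for $\kappa=0$ this is the inequality of \cite{LP}). Given $i<j$, write $\zeta:=\eta_j-\eta_i$, $b:=v_j$, $c:=v_i$, $a:=b-c=\nabla\zeta$, and let $e,r_t$ be as in Lemma \ref{le:hl}. Then
\begin{equation}\label{eq:two}
\ell_i^2\leq t\int_0^t|v_i|^2\circ F^i_s\,\d s,\qquad\qquad d_{ij}^2\geq2t\big((\zeta+r_t)\circ F_t^j-\zeta\circ F_t^i\big).
\end{equation}
After division by $t^2$, the right hand sides converge in $L^2$ to $|v_i|^2$ and $|v_i-v_j|^2$. Since $\sum_{i<j}|v_i-v_j|^2=3\sum_i|v_i|^2$, inequality \eqref{eq:lp} forces $\ell_i/t\to|v_i|$ and $d_{ij}/t\to|v_i-v_j|$ in measure. Therefore
\begin{equation}\label{eq:area}
t^{-4}\int\rho\,\ell_i^2\ell_j^2\sin^2\theta_{ij}\to\int\rho|v_i\wedge v_j|^2=\int\rho|v_1\wedge v_2|^2 .
\end{equation}

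\emph{Step 2: expansion of \eqref{eq:two}.} Write $\av g:=\int\rho g$, and extend this notation by $\av{xg}:=-\int g\,\div(\rho x)$ for $g\in L^2$ and $x\in\cV$. The density of $(F^j_t)_*(\rho\mm)$ is $(1+O(t))\,\rho\circ F^j_{-t}$, which is $\rho+O(t)$ in $L^2$. By density of $W^{1,2}$ in $L^2$ it follows that
\begin{equation}\label{eq:weakder}
\av{g_t\circ F^j_t}=\av{g_t}+t\av{bg}+o(t)\qquad\text{whenever }g_t\to g\text{ in }L^2 .
\end{equation}
In particular $\av{\zeta\circ F_t^j}$ has the expected Taylor expansion to third order, and $\av{e\circ F_t^j}$, $\av{|b|^2\circ F_t^j}$ have it to second order. By \eqref{eq:hj},
\[
r_t=-te+t^2q_t,\qquad\text{where}\quad t^2q_t:=-\int_0^t\big(ar_s+\tfrac12|\nabla r_s|^2\big)\d s .
\]
Lemma \ref{le:hl} and the bound $|\nabla r_s|\leq C$ give $q_t\to\frac12ae$ in $L^2$. Inserting the resulting expansion of $r_s$ in $\av{ar_s}$ we find
$t^2\av{q_t}=\frac{t^2}2\av{ae}-\frac{t^3}6\av{a^2e+|\nabla e|^2}+o(t^3)$. Using \eqref{eq:weakder} for $q_t$, we arrive at
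\begin{align*}
\av{d_{ij}^2}&\geq t^2\av{|a|^2}+t^3\av{(b^2-c^2)\zeta-(b+c)e}+t^4\big(T_{ij}-\tfrac13\av{|\nabla e|^2}\big)+o(t^4),\\
3\av{\ell_i^2}&\leq3t^2\av{|v_i|^2}+3t^3\av{\la\nabla_{v_i}v_i,v_i\ra}+t^4\av{v_i\la\nabla_{v_i}v_i,v_i\ra}+o(t^4),
\end{align*}
where products of fields denote compositions of derivations and
\[
T_{ij}:=\av{\tfrac13(b^3-c^3)\zeta-bce-\tfrac13a^2e}.
\]
By the symmetry of $\Hess\zeta$ we have $(b^2-c^2)\zeta-(b+c)e=\la\nabla_bb-\nabla_cc,b-c\ra$. As $\sum_iv_i=0$, the sum of these terms over $i<j$ is $3\sum_i\la\nabla_{v_i}v_i,v_i\ra$. So the terms of order $t^2$ and $t^3$ cancel in \eqref{eq:lp}, and by \eqref{eq:area}
\begin{equation}\label{eq:t4}
\kappa\av{|v_1\wedge v_2|^2}\leq\sum_i\av{v_i\la\nabla_{v_i}v_i,v_i\ra}-\sum_{i<j}\big(T_{ij}-\tfrac13\av{|\nabla e|^2}\big).
\end{equation}

\emph{Step 3: identification of the curvature.} Write $\equiv$ for equality up to terms bounded by a universal multiple of the last integral in \eqref{eq:err}. Thus $\av{|\nabla e|^2}\equiv0$. For $x,y,z,w$ in the real span of $v_1,v_2$ put $S_w(x,y,z):=\av{x\la\nabla_yw,z\ra}$. This is multilinear and symmetric in $y,z$, and for the fields occurring below \eqref{eq:R} gives
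\[
S_w(x,y,z)-S_w(y,x,z)\equiv\Rm(x,y,w,z)(\rho).
\]
We have $\av{b^3\zeta}=S_b(b,b,a)+S_a(b,b,b)$, the same with $c$ in place of $b$, and $\av{xye}=S_a(x,y,a)$. Substituting $b=c+a$ in the terms $S_a$ we get
\begin{align*}
3T_{ij}-S_b(b,b,b-c)-S_c(c,c,c-b)&=S_a(a,c,c)-S_a(c,a,c)+S_a(c,a,a)-S_a(a,c,a)\\
&\equiv\Rm(a,c,a,c)(\rho)+\Rm(c,a,a,a)(\rho)\\
&=-\Rm(v_1,v_2,v_2,v_1)(\rho).
\end{align*}
Since $\sum_{i\neq j}(v_j-v_i)=3v_j$ for each $j$, summation gives
\[
\sum_{i<j}T_{ij}\equiv\sum_jS_{v_j}(v_j,v_j,v_j)-\Rm(v_1,v_2,v_2,v_1)(\rho).
\]
Together with \eqref{eq:t4} this is the claim.
\end{proof}

The error in \eqref{eq:err} is not tensorial, and this allows us to remove it.

\begin{proof}[Proof of $(i)\Rightarrow(ii)$]
Put $\cS(X,Y)(\rho):=\Rm(X,Y,Y,X)(\rho)-\kappa\int\rho|X\wedge Y|^2$. By approximation we can assume $X=\sum a_i\nabla f_i$ and $Y=\sum b_i\nabla f_i$ with $a_i,b_i\in\cA$ and $f_i\in\cT$. Fix $\alpha>0$. Finite sums of tensors $g\,\d f\otimes\d f'$ with $g,f,f'\in\cT$ are dense in $L^2$. Hence, after enlarging the family $(f_i)$, there are symmetric matrices $(c_{ij})$, $(c'_{ij})$ with entries in $\cA$ such that
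\[
\Big\|\sum a_i\Hess f_i-\sum c_{ij}\,\d f_i\otimes\d f_j\Big\|_2\leq\alpha,\qquad
\Big\|\sum b_i\Hess f_i-\sum c'_{ij}\,\d f_i\otimes\d f_j\Big\|_2\leq\alpha .
\]
A positive functional on $\cA\ni1$ is continuous for the $L^\infty$ norm. By \eqref{eq:err}, so is $\cS(\nabla\eta_1,\nabla\eta_2)$ for $\eta_1,\eta_2\in\cT$. By tensoriality and polarization there are therefore $L^\infty$-continuous functionals $\cS_{ijlm}$ such that
\begin{equation}\label{eq:polar}
\cS\Big(\sum\tilde a_i\nabla f_i,\sum\tilde b_i\nabla f_i\Big)(\rho)=\sum\cS_{ijlm}(\tilde a_i\tilde a_j\tilde b_l\tilde b_m\rho)\qquad\forall\tilde a_i,\tilde b_i,\rho\in\cA .
\end{equation}
Given $\tau>0$, compose the bounded map $(a,b,f,c,c')$ with a fine Lipschitz partition of unity of a Euclidean ball. This gives a finite partition of unity $(\chi_q)\subset\cA$ such that on $\{\chi_q>0\}$ the map is within $\tau$ of a constant $(a^q,b^q,f^q,c^q,c'^q)$. Define
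\[
\eta_1^q:=\sum a_i^qf_i-\frac12\sum c_{ij}^q\big((f_i-f_i^q)(f_j-f_j^q)-f_i^qf_j^q\big)\in\cT,
\]
and define $\eta_2^q$ in the same way from $b^q,c'^q$. On $\{\chi_q>0\}$ we have
\[
\nabla\eta_1^q=\sum(a_i+O(\tau))\nabla f_i,\qquad\Hess\eta_1^q=\sum(a_i+O(\tau))\Hess f_i-\sum(c_{ij}+O(\tau))\,\d f_i\otimes\d f_j,
\]
and similarly for $\eta_2^q$. Apply \eqref{eq:err} to $\eta_1^q,\eta_2^q,\rho\chi_q$, add over $q$ and let $\tau\downarrow0$ using \eqref{eq:polar}. The result is
$\cS(X,Y)(\rho)\geq-C\|\rho\|_\infty(\|X\|_\infty^2+\|Y\|_\infty^2)\alpha^2$, and $\alpha$ is arbitrary.
\end{proof}

\subsection{A uniqueness result for the transport of vector fields}

The next statement uses neither $(i)$ nor $(ii)$. Notice that no regularity is required of $X$.

\begin{proposition}\label{prop:uniq}
Let $\eta\in\cD$ be $1$-Lipschitz with $\Delta\eta\in L^\infty$, let $v:=\nabla\eta$ and $L\in\R$. Let $X\in L^2(T\X)$ vanish a.e.\ on $\{|v|<1\}$ and satisfy
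\begin{equation}\label{eq:adj}
\int\la X,\nabla_vY\ra=0\qquad\text{for every }Y\in\cV\text{ vanishing on }\{\eta\geq L\}.
\end{equation}
Then $X=0$ a.e.\ on $\{\eta<L\}$.
\end{proposition}
\begin{proof}
Let $F$ be the flow of $v$ and $H:=\Hess\eta$. The constants $C$ depend only on $K$ and $\eta$.

\emph{Step 1: a commutator estimate.} Let $\rho\in L^2$ with $|\rho|\leq1$. For $|t|\leq1$ let $\rho_t$ be the density of $(F_t)_*(\rho\mm)$, and put $u_t:=J_h\rho_t\in\cD$. The curve $\rho_t$ is continuous in $L^2$ and $\frac\d{\d t}\int\rho_t\xi=\int\rho_t\,v\xi$ for $\xi\in W^{1,2}$. Hence $u_t$ is continuous in $D(\Delta)$ and $C^1$ in $W^{1,2}$. Put $c_t:=\partial_tu_t+vu_t\in W^{1,2}$. For $\xi\in\fsm$, integration by parts gives
\[
\int\Delta u\,v\xi+\Delta\xi\,vu=\int\Delta\eta\la\nabla u,\nabla\xi\ra-2H(\nabla u,\nabla\xi),
\]
and therefore
\begin{align*}
\int c\,\xi+h^2\la\nabla c,\nabla\xi\ra&=\int(u-h^2\Delta u)\,v\xi+(\xi-h^2\Delta\xi)\,vu\\
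&=\int-u\xi\Delta\eta+h^2\la2H\nabla u-\Delta\eta\nabla u,\nabla\xi\ra .
\end{align*}
By density we can take $\xi=c$ in the outer terms. Since $|H|,\Delta\eta\in L^2$, \eqref{eq:res} yields $\|c_t\|_2+h\|\nabla c_t\|_2\leq C$. As $\partial_t\nabla u+\nabla_v\nabla u=\nabla c-H\nabla u$, the fields $Y_t:=h\nabla u_t$ satisfy
\begin{equation}\label{eq:comm}
\|k_t\|_2\leq C,\qquad\text{where}\quad k_t:=|\partial_tY_t+\nabla_vY_t|+|Y_t||\Delta\eta| .
\end{equation}
The point is that $C$ depends neither on $h$ nor on $\rho$. By linearity we can allow complex valued $\rho$.

\emph{Step 2: weak derivatives are derivatives along the flow.} Let $a\in L^2$ and $b\in L^1$ satisfy $\int a\,\div(\xi v)=-\int b\xi$ for all $\xi\in W^{1,2}\cap L^\infty$. We claim that $a\circ F_t-a=\int_0^tb\circ F_s\,\d s$ for $|t|\leq1$. Indeed,
\[
\frac\d{\d t}\int au_t=\int a(c_t+u_t\Delta\eta)+\int bu_t .
\]
As $h\downarrow0$ the functions $c_t+u_t\Delta\eta$ stay bounded in $L^2$. They tend weakly to $0$, because their integral against $\xi\in W^{1,2}$ is $\int\rho_t\,vJ_h\xi-u_t\,v\xi$. Moreover $u_t\to\rho_t$ boundedly and in $L^2$. Hence $\int a(\rho_t-\rho)=\int_0^t\!\int b\rho_s\,\d s$ for every $\rho$, which is the claim.

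\emph{Step 3: an estimate along trajectories.} Fix $L'<L$ and a Lipschitz function $\chi$ of $\eta$, equal to $1$ on $\{\eta\leq L'\}$ and to $0$ on $\{\eta\geq L\}$. By \eqref{eq:adj} with $Y=\xi\chi Y_t$, Step 2 applies to
\[
a_t:=\chi\la X,Y_t\ra,\qquad b_t:=\la X,\nabla_v(\chi Y_t)\ra-a_t\Delta\eta .
\]
In $L^1$ the curve $a_t$ is $C^1$ and $b_t$ is continuous. Thus $a_t\circ F_t$ is $C^1$ with derivative $(\partial_ta_t+b_t)\circ F_t$. On $\{\eta<L'\}$ we have $|\partial_ta_t+b_t|\leq|X|k_t$, and this set is invariant under the backward flow.

Let $\tau\in(0,1]$, $I:=[-\tau,0]$ and $n_x(t):=|X|(F_tx)$. By the group property and Fubini's theorem, for a.e.\ $x\in\{\eta<L'\}$ and a.e.\ $(t,t')\in I^2$,
\[
|a_0(F_tx)|\leq C\,n_x(t')+\int_In_x(s)\,k_{s-t}(F_sx)\,\d s .
\]
Let $A_\tau$ be the set of $x\in\{\eta<L'\}$ such that $n_x$ vanishes on a subset of $I$ of positive measure, but not a.e.\ on $I$. For $x\in A_\tau$ we can pick $t'$ with $n_x(t')=0$. The Cauchy--Schwarz inequality and \eqref{eq:comm} then give
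\begin{equation}\label{eq:tau2}
\int_{A_\tau}\frac{\int_I|\la X,Y_0\ra|^2(F_tx)\,\d t}{\int_In_x^2(t)\,\d t}\,\d\mm(x)\leq\int_I\!\int_I\|k_{s-t}\circ F_s\|_2^2\,\d s\,\d t\leq C\tau^2 .
\end{equation}

\emph{Step 4: oscillating data.} For $g\in\cT$ and $\phi\in L^2$ we have
\begin{equation}\label{eq:osc}
h\nabla J_h(\phi\,\ee^{\ii g/h})-\ii\phi\,\ee^{\ii g/h}\frac{\nabla g}{1+|\nabla g|^2}\to0\qquad\text{in }L^2\text{ as }h\downarrow0 .
\end{equation}
By \eqref{eq:res} it suffices to check this on the dense set of functions $\phi=(1+|\nabla g|^2)\xi$, $\xi\in\cT$. For these it follows from \eqref{eq:res} and the identity $(1-h^2\Delta)(\xi\ee^{\ii g/h})=\phi\,\ee^{\ii g/h}+O(h)$ in $L^2$.

Let $E=\sum_j1_{B_j}\nabla g_j$ be a finite sum with $g_j\in\cT$ and $B_j$ disjoint of finite measure, and choose $\rho:=\sum_j1_{B_j}\ee^{\ii g_j/h}$. By \eqref{eq:osc}, $|\la X,Y_0\ra|\to|\la X,E\ra|/(1+|E|^2)$ in $L^1$. Such fields $E$ are dense in $L^2(T\X)$, so a sequence of them converges to $X/|X|$ a.e.\ on $\{X\neq0\}$. Two applications of Fatou's lemma let us replace $|\la X,Y_0\ra|$ by $|X|/2$ in \eqref{eq:tau2}. That is,
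\[
\mm(A_\tau)\leq C\tau^2 .
\]

\emph{Step 5: conclusion.} Fix $T>0$, let $\tau:=T/m$ with $m$ a large integer, and cover $[-T,0]$ by the overlapping intervals $I-j\tau/2$, $0\leq j\leq2m-2$. Suppose that $\eta(x)<L'$ and that $n_x$ vanishes on a subset of $[-T,0]$ of positive measure, but not a.e. Then the same happens on one of these intervals, so that $F_{-j\tau/2}(x)\in A_\tau$ for some $j$. The set of such $x$ thus has measure at most $C_T/m$ for every large $m$, and is negligible.

Hence for a.e.\ $x\in\{\eta<L'\}$ either $n_x=0$ a.e.\ on $(-\infty,0]$, or $n_x>0$ a.e.\ there. In the second case $|v|(F_tx)=1$ for a.e.\ $t<0$, so $\eta(F_tx)=\eta(x)+t$, which is impossible because $\eta$ is bounded. So $|X|\circ F_t=0$ a.e.\ on $\{\eta<L'\}$ for a.e.\ $t<0$. Let $t\uparrow0$ and then $L'\uparrow L$.
\end{proof}

\subsection{Hessian comparison}

In this subsection we assume $(ii)$. Let $\sn$ solve $\sn''+\kappa\sn=0$ with $\sn(0)=0$, $\sn'(0)=1$, and put $\ct:=\sn'/\sn$. Fix $R>0$ with $\kappa R^2<\pi^2/4$, so that $\ct>0$ on $(0,R]$. Fix also $p\in\X$ and $\delta\in(0,R/10)$, and write $\sfd_p:=\sfd(p,\cdot)$.

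Without a dimension bound there is no Laplacian comparison for $\sfd_p$, so we begin by approximating it.

\begin{lemma}\label{le:U}
There are $1$-Lipschitz functions $0\leq\psi_n\leq U_n\leq R$ in $\cA$, both converging pointwise to $\min\{\sfd_p+\delta,R\}$, such that $\mm(\{U_n<R\})<\infty$, $\Delta U_n\leq C_n$ and
\[
|\nabla U_n|=1\quad\text{a.e.\ on}\quad\Omega_n:=\{4\delta<U_n<R,\ U_n<\psi_n+\delta\}.
\]
\end{lemma}
\begin{proof}
Let $D:=\min\{\sfd_p,R\}$ and $D_n:=R+\int\ee^{Kt}P_t(D-R)\,\vartheta_n(t)\,\d t$, where $\vartheta_n$ is a smooth probability density with compact support in $(0,1/n)$. Then $D_n$ is $1$-Lipschitz, $0\leq D_n\leq R$, $D_n-R\in\cT$ and $D_n\to D$ pointwise. Pick a smooth $\Phi$ with $\Phi(0)=\delta$, $\Phi=R$ on $[2\delta,\infty)$ and $\min\{s+\delta,R\}\leq\Phi(s)\leq R$ for $s\geq0$. Put
\[
f:=\Phi(D_n),\qquad\psi_n:=\min\{D_n+\delta,R\},\qquad U_n:=\inf_y\{f(y)+\sfd(\cdot,y)\}=\inf_{0<t\leq2R}\{Q_tf+t/2\}.
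\]
We have $\psi_n\leq U_n\leq\min\{f,f(p)+\sfd_p\}$. This gives the convergence, and also shows that $\{U_n<R\}\subset\{D_n<R-\delta\}$ has finite measure.

As $f-R\in\cT$, by \eqref{eq:hj} there is a dense sequence $(t_j)$ in $(0,2R)$ at which $\partial_tQ_tf=-\frac12|\nabla Q_tf|^2$ a.e. Let $U^m:=\min_{j\leq m}\{Q_{t_j}f+t_j/2\}$. By Lemmas \ref{le:hl} and \ref{le:conv}, $\Delta U_n\leq C_n$ and $\nabla U^m\to\nabla U_n$ in $L^2$ on bounded sets.

If $x\in\Omega_n$, then $D_n(x)>2\delta$ and so $U_n(x)<R=f(x)$. Hence the minimum points of $h(t):=Q_tf(x)+t/2$ lie in $(0,2R)$. The function $h$ is locally semiconcave, so $h'(t)\to0$ as $t$ tends to a minimum point through points of differentiability. By locality, for a.e.\ $x\in\Omega_n$ we have $|\nabla U^m|^2(x)=1-2h'(t_j)$, where $j\leq m$ is a minimizing index. This tends to $1$ as $m\to\infty$.
\end{proof}

Until Proposition \ref{prop:hessd} we fix $n$ and omit it from the notation. We call $\sigma$ \emph{admissible} if it is Lipschitz with bounded support, $0\leq\sigma\leq1$, and it vanishes outside
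\[
\Omega':=\{7\delta<U<R,\ U<\psi+\delta/2\}.
\]

\begin{proposition}[Index inequality]\label{prop:index}
There is $\Lambda>0$ with the following property. For every admissible $\sigma$ there are functions $0\leq\lambda,\nu\leq\Lambda$, with $\lambda=0$ a.e.\ on $\{|\nabla U|<1\}$ and $\nu=0$ a.e.\ on $\{U\geq6\delta\}$, such that
\begin{equation}\label{eq:cont}
\int\lambda\la\nabla U,\nabla\xi\ra=\int(\sigma-\nu)\xi\qquad\forall\xi\in\cA
\end{equation}
and, for every $W\in\cV$ vanishing on $\{U<6\delta\}$,
\begin{equation}\label{eq:index}
\bH U(W)(\sigma)\leq\int\lambda\big(|\nabla_{\nabla U}W|^2-\kappa|W\wedge\nabla U|^2\big).
\end{equation}
\end{proposition}
\begin{proof}
For $w\in W^{1,2}$ we write $u:=U-R+w\in W^{1,2}$ and $e:=\frac12|\nabla u|^2$.

\emph{Step 1: a Hardy inequality.} Let $\Delta U\leq C_0$ with $C_0>0$. Let $\chi_1$ be continuous, zero on $[0,4\delta]$, affine on $[4\delta,5\delta]$ and equal to $(\ee^{C_0(R-s)}-1)/C_0$ on $[5\delta,R]$. On the last interval $-\chi_1'-C_0\chi_1=1$. Let $\chi_2$ be Lipschitz and non-increasing, equal to $1$ on $[0,\delta/2]$ and to $0$ on $[\delta,\infty)$. The function $\omega:=\chi_1(U)\chi_2(U-\psi)$ vanishes outside $\Omega$, and on $\Omega$ we have $\la\nabla U,\nabla(U-\psi)\ra\geq0$. Testing $\Delta U\leq C_0$ with $\omega w^+$ we get
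\[
\int\omega\la\nabla w^+,\nabla U\ra\geq\int_\Omega w^+\chi_2\,(-\chi_1'-C_0\chi_1)\geq\int_{\Omega'}w^+-C\int_{\{U\leq5\delta\}}w^+ .
\]
On $\Omega$ we also have $\la\nabla w,\nabla U\ra\leq e-\frac12$. So there is $\Lambda$, independent of $\sigma$ and $w$, such that
\begin{equation}\label{eq:hardy}
\int\sigma w\leq\frac\Lambda2\int_\Omega(e-\tfrac12)^++\Lambda\int_{\{U\leq5\delta\}}w^+ .
\end{equation}

\emph{Step 2: the penalized problem.} Let $c:\X\to[0,\Lambda]$ be Lipschitz, equal to $\Lambda$ on $\{U\leq5\delta\}$ and to $0$ on $\{U\geq6\delta\}$. Fix $\mu>\Lip(\sigma)+\Lip(c)+2|K|(\Lambda+1)$. For $\eps\in(0,\frac12)$ let $\theta$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\eps^2,\infty)$. Let $\Theta(s):=\int_0^s\theta$, so that $s^+-\eps^2\leq\Theta(s)\leq s^+$. Let $w=w_\eps$ minimize the convex, continuous and coercive functional
\[
\mathcal J(w):=\int\eps e+\Lambda\Theta(e-\tfrac12)+c\,\Theta(w)+\tfrac\mu2w^2-\sigma w
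\]
on $W^{1,2}$. The Euler--Lagrange equation is
\begin{equation}\label{eq:el}
-\div(\beta\nabla u)=g,\qquad\beta:=\eps+\Lambda\theta(e-\tfrac12),\qquad g:=\sigma-c\,\theta(w)-\mu w\in W^{1,2}.
\end{equation}
From $\mathcal J(w)\leq\mathcal J(0)$, \eqref{eq:hardy} and $\mm(\{U<R\})<\infty$ we deduce
\[
\frac\eps2\|\nabla u\|_2^2+\frac\Lambda2\int\Theta(e-\tfrac12)+\frac\mu2\|w\|_2^2\leq\frac\eps2\|\nabla U\|_2^2+C\eps^2 .
\]
Thus $w\to0$ in $L^2$ and $\limsup\|\nabla u\|_2\leq\|\nabla U\|_2$ as $\eps\downarrow0$. Consequently
\begin{equation}\label{eq:strong}
w\to0\ \text{ in }W^{1,2},\qquad\qquad B:=\eps e+\Lambda\Theta(e-\tfrac12)\to0\ \text{ in }L^1 .
\end{equation}
For $M$ large and independent of $\eps$ we have $g<0$ on $\{u>M\}$ and $g>0$ on $\{u<-M\}$. Testing \eqref{eq:el} with $(\pm u-M)^+$ shows that $|u|\leq M$.

\emph{Step 3: regularity.} We first argue in the manner of \cite{BS}. Let $\tilde u:=\ee^{Kt}P_tu$, so that $|\nabla\tilde u|\leq P_t|\nabla u|$. By Jensen's inequality the convex functional $\int\Theta(e-\frac12)$ does not increase when $u$ is replaced by $\tilde u$. Hence $\int\theta(e-\frac12)\la\nabla u,\nabla(u-\tilde u)\ra\geq0$, and \eqref{eq:el} gives
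\[
\eps\int\la\nabla u,\nabla(u-\tilde u)\ra\leq\int g(u-\tilde u).
\]
The right hand side is $O(t)$, because $g,u\in W^{1,2}$. By the spectral theorem $u\in D(\Delta)$. Put $H:=\Hess u$.

Let $\phi\geq0$ be smooth, non-decreasing and constant near $+\infty$. Then $\div(\phi(e)\nabla u)=\phi(e)\Delta u+\phi'(e)H(\nabla u,\nabla u)$ and
\begin{equation}\label{eq:boch2}
\int\phi(e)\big(|H|^2+K|\nabla u|^2\big)\leq\int\Delta u\,\div(\phi(e)\nabla u).
\end{equation}
For test functions this follows from \eqref{eq:boch}, and all terms are continuous in the graph norm of $\Delta$, for which test functions are dense.

Choose $\phi$ zero on $(-\infty,2]$ and positive on $(2,\infty)$. On $\{e>2\}$ we have $(\eps+\Lambda)\Delta u=-g$ and $\la\nabla w,\nabla u\ra\geq\frac12|\nabla u|^2\geq|\nabla u|$. Thus \eqref{eq:boch2} gives
\[
K(\eps+\Lambda)\int\phi(e)|\nabla u|^2\leq\int\phi(e)\la\nabla g,\nabla u\ra\leq\frac{\Lip(\sigma)+\Lip(c)-\mu}2\int\phi(e)|\nabla u|^2 .
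\]
By the choice of $\mu$ we get $|\nabla u|\leq2$. In particular $u\in\cD$ and $\beta\in\cA$.

Next take $\phi(e)=\beta$ in \eqref{eq:boch2}, to get $\int\beta|H|^2\leq C+\int\la\nabla g,\nabla u\ra$. The last integral is bounded above uniformly in $\eps$, because
\[
-\int\la\nabla(c\,\theta(w)),\nabla U+\nabla w\ra\leq C_0\int c+\int|\nabla c||\nabla w| .
\]
Therefore $\nabla B=\beta\nabla e=\beta H\nabla u$ is bounded in $L^2$. Since $B$ is uniformly bounded, \eqref{eq:strong} implies that $\nabla B\to0$ weakly in $L^2$.

\emph{Step 4: use of the curvature bound.} Since $\nabla_{\nabla u}\nabla u=\nabla e$ and $[W,\nabla u]=HW-\nabla_{\nabla u}W$, formulas \eqref{eq:R} and \eqref{eq:el} give
\begin{align*}
\Rm(W,\nabla u,\nabla u,W)(\beta)=\int&-\la\nabla e,\div(\beta W\otimes W)\ra-gH(W,W)\\
&+\beta\big(2\la HW,\nabla_{\nabla u}W\ra-|HW|^2\big).
\end{align*}
The last bracket is at most $|\nabla_{\nabla u}W|^2$. Moreover
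\[
\la\nabla e,\div(\beta W\otimes W)\ra=\Lambda\theta'(e-\tfrac12)(We)^2+\la\nabla B,\div(W\otimes W)\ra\geq\la\nabla B,\div(W\otimes W)\ra .
\]
As $cW=0$, inequality \eqref{eq:sec} yields
\[
\bH u(W)(\sigma-\mu w)\leq\int\beta\big(|\nabla_{\nabla u}W|^2-\kappa|W\wedge\nabla u|^2\big)-\int\la\nabla B,\div(W\otimes W)\ra .
\]
Let $\lambda$ and $\nu$ be weak$^*$ limits in $L^\infty$ of $\beta$ and $c\,\theta(w)$ along a sequence $\eps\downarrow0$. By \eqref{eq:strong} and the uniform bounds on $u$ and $|\nabla u|$, the left hand side tends to $\bH U(W)(\sigma)$, the factor multiplying $\beta$ converges in $L^1$, and $\lambda=0$ on $\{|\nabla U|<1\}$. This proves \eqref{eq:index}. Passing to the limit in \eqref{eq:el} gives \eqref{eq:cont} for $\xi\in W^{1,2}$. It extends to $\cA$ by cut-off, because $\lambda,\nu,\sigma$ vanish outside $\{U<R\}$.
\end{proof}

The field $\nabla U$ is too rough for Proposition \ref{prop:uniq}. An obstacle problem (compare \cite{GM}) shows that it agrees with a regular one on a large set.

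\begin{lemma}\label{le:obst}
For every $N>0$ there is a $1$-Lipschitz $\eta\in\cD$ with $\Delta\eta\in L^\infty$ such that $z:=U-\eta\geq0$, $\mm(\{z>0\})\leq C/N$ with $C$ independent of $N$, and
\begin{equation}\label{eq:contact}
\lim_{s\downarrow0}\bH U(W)\big(\sigma(1-z/s)^+\big)=\int_{\{z=0\}}\sigma\Hess\eta(W,W)
\end{equation}
for every $W\in\cV$ and every admissible $\sigma$.
\end{lemma}
\begin{proof}
Put $k:=|K|$ and $V:=U-R\leq0$, so that $(k-\Delta)V\geq-C_1$ weakly for some $C_1>0$. For $j\in\mathbb N$, the map $f\mapsto(j+k-\Delta)^{-1}\min\{N+jf,jV\}$ is a strict contraction of $L^2$. By the gradient estimate for $P_t$, it preserves the closed set of $1$-Lipschitz functions with values in $[-R,0]$. Its fixed point $f_j$ solves
\[
(k-\Delta)f_j=g_j:=\min\{N,j(V-f_j)\}.
\]
Testing with $(f_j-V-C_1/j)^+$ gives $f_j\leq V+C_1/j$. Hence $-C_11_{\{V<0\}}\leq g_j\leq N$. From $f_j\leq0$ we get $(k-\Delta)^{-1}g_j^+\leq(k-\Delta)^{-1}g_j^-$, so by conservation of mass $\int g_j^+\leq\int g_j^-\leq C_1\mm(\{V<0\})$.

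A subsequence of $(f_j)$ therefore converges, pointwise and weakly in $D(\Delta)$, to a $1$-Lipschitz $f^N\leq V$ with $-N-kR\leq\Delta f^N\leq C_1$. On $\{f^N<V\}$ we have $g_j\to N$, so Fatou's lemma gives $N\mm(\{f^N<V\})\leq C_1\mm(\{V<0\})$. Put $\eta:=f^N+R$.

For $f\in\cD$ we have $\Delta f=0$ a.e.\ on $\{\nabla f=0\}$. To see this, test $\Delta f$ with $\xi(1-|\nabla f|^2/s)^+$, where $\xi$ is Lipschitz with bounded support, and note that $\int_{\{0<|\nabla f|^2<s\}}|\xi||\Hess f|\to0$ as $s\downarrow0$. It follows that
\[
\Delta(f^{N'}-f^N)\leq C_N\big(1_{\{z>0\}}+1_{\{f^{N'}<V\}}\big).
\]
Letting $N'\to\infty$ we get $-\int\la\nabla z,\nabla\xi\ra\leq C_N\int_{\{z>0\}}\xi$ for Lipschitz $\xi\geq0$ with bounded support. Take $\xi=\sigma\chi_s$, where $\chi_s:=(1-z/s)^+$. Since $\nabla z=0$ a.e.\ on $\{z=0\}$,
\[
\frac1s\int_{\{z<s\}}\sigma|\nabla z|^2\leq\int\chi_s\la\nabla z,\nabla\sigma\ra+C_N\int_{\{z>0\}}\sigma\chi_s\to0 .
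\]
Hence $\bH z(W)(\sigma\chi_s)=\frac1s\int_{\{z<s\}}\sigma(Wz)^2-\int\chi_s\la\nabla z,\div(\sigma W\otimes W)\ra\to0$, which is \eqref{eq:contact}.
\end{proof}

\begin{proposition}\label{prop:hessU}
For every admissible $\sigma$ and every $W\in\cV$,
\[
\bH U(W)(\sigma)\leq\int\sigma\ct(U-6\delta)\big(|W|^2-\la W,\nabla U\ra^2\big).
\]
\end{proposition}
\begin{proof}
Multiplying $W$ by a function of $U$, we can assume that it vanishes on $\{U<6\delta\}$. Let $\eta,z,\chi_s$ be as above, $Z:=\{z=0\}$ and $v:=\nabla\eta$.

\emph{Step 1: reduction to $Z$.} Apply Proposition \ref{prop:index} to $\sigma(1-\chi_s)$. By \eqref{eq:cont} with $\xi=U$, the corresponding $\lambda\leq\Lambda$ has integral at most $R\,\mm(\X\setminus Z)\leq C/N$. So the right hand side of \eqref{eq:index} tends to $0$ as $N\to\infty$, uniformly in $s$. The integrand in the statement is non-negative. By \eqref{eq:contact} it therefore suffices to prove, for fixed $N$, that
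\begin{equation}\label{eq:onZ}
\int_Z\sigma\Hess\eta(W,W)\leq\int_Z\sigma\ct(U-6\delta)\big(|W|^2-\la W,\nabla U\ra^2\big).
\end{equation}

\emph{Step 2: the index inequality on $Z$.} Apply Proposition \ref{prop:index} to $\sigma\chi_s$ and take weak$^*$ limits as $s\downarrow0$. We obtain $\lambda,\nu$ with the same properties as there, except that $\sigma$ is replaced by $\sigma1_Z$ in \eqref{eq:cont} and the left hand side of \eqref{eq:index} by $\int_Z\sigma\Hess\eta(W,W)$.

The choice $\xi=z$ gives $\int\lambda(1-\la\nabla U,v\ra)=-\int\nu z$. Hence $\nu z=0$, and $v=\nabla U$ a.e.\ on $\{\lambda>0\}$. Then $\xi=zU$ gives $\int\lambda z=0$, so $\lambda$ vanishes outside $Z$.

For $Y\in\cV$ put $Y^\perp:=Y-\la Y,v\ra v\in\cV$. Almost everywhere on $\{|v|=1\}$, a set which contains $\{\lambda>0\}$ and $Z\cap\Omega$ up to negligible sets, we have $\Hess\eta(v,\cdot)=\frac12\d|v|^2=0$ and thus $|\nabla_vY^\perp|\leq|\nabla_vY|$. Let ${\sf s}:=\sn((U-6\delta)^+)$ and ${\sf h}:={\sf s}\,\sn'((U-6\delta)^+)$. Almost everywhere on $\{\lambda>0\}$,
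\[
|\nabla_v({\sf s}Y^\perp)|^2-\kappa|{\sf s}Y^\perp\wedge v|^2=v\big({\sf h}|Y^\perp|^2\big)+{\sf s}^2|\nabla_vY^\perp|^2 .
\]
Use the field ${\sf s}Y^\perp$ in the index inequality and $\xi={\sf h}|Y^\perp|^2$ in \eqref{eq:cont}. Since $\nu{\sf h}=0$, we get
\begin{equation}\label{eq:Q}
\mathcal Q(\sigma,Y):=\int_Z\sigma\big({\sf s}^2\Hess\eta(Y,Y)-{\sf h}|Y^\perp|^2\big)\leq\sn(R)^2\int\lambda|\nabla_vY|^2\qquad\forall Y\in\cV .
\end{equation}

\emph{Step 3: almost parallel fields.} Suppose first that $\sigma$ vanishes outside $\{L\leq U\leq L+2\tau\}$. The choices $\xi=(U-L-2\tau)^+$ and $\xi=(U-L)^+$ in \eqref{eq:cont} show that
\begin{equation}\label{eq:shell}
\lambda=0\ \text{ a.e.\ on }\{U>L+2\tau\},\qquad\qquad\int_{\{U\geq L\}}\lambda\leq2\tau\int\sigma .
\end{equation}
Let $Y'$ range over the fields in $\cV$ vanishing on $\{\eta\geq L\}$. We claim that the fields $\nabla_vY'$ are dense among those which are square integrable for $\lambda1_{\{\eta<L\}}\mm$. Indeed, if $X_0$ is orthogonal to all of them, then Proposition \ref{prop:uniq} applies to $X:=\lambda1_{\{\eta<L\}}X_0$ and gives $X=0$.

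Adding $Y'$ to $Y$ changes neither $\mathcal Q(\sigma,Y)$ nor the values of $\nabla_vY$ on $\{\eta\geq L\}$. Hence \eqref{eq:Q} improves to
\[
\mathcal Q(\sigma,Y)\leq\sn(R)^2\int_{\{U\geq L\}}\lambda|\nabla Y|^2 .
\]
Using a Lipschitz partition of unity in the variable $U$, write a general admissible $\sigma$ as a finite sum of admissible $\sigma_i$ vanishing outside $\{i\tau\leq U\leq(i+2)\tau\}$. Let $\lambda_i$ be the corresponding densities. By \eqref{eq:shell} the function $\sum_i\lambda_i1_{\{U\geq i\tau\}}$ is at most $3\Lambda$ and has integral at most $2\tau\int\sigma$. Adding over $i$ and letting $\tau\downarrow0$, we get $\mathcal Q(\sigma,Y)\leq0$. For $Y:=W/\max\{{\sf s},\sn(\delta)\}$ this is \eqref{eq:onZ}.
\end{proof}

\begin{proposition}[Hessian comparison]\label{prop:hessd}
Let $\sigma\geq0$ be Lipschitz and supported in $\{r\leq\sfd_p\leq R-r\}$ for some $r>0$. Then
\[
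\bH\sfd_p(W)(\sigma)\leq\int\sigma\ct(\sfd_p)\big(|W|^2-\la W,\nabla\sfd_p\ra^2\big)\qquad\forall W\in\cV .
\]
\end{proposition}
\begin{proof}
We can assume $\sigma\leq1$ and take $\delta<r/8$. Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,\delta/4]$ and to $0$ on $[\delta/2,\infty)$. Then
\[
\sigma_n:=\sigma\,\chi\big(|U_n-\sfd_p-\delta|+U_n-\psi_n\big)
\]
is admissible for $U_n$. These functions are equi-Lipschitz and $\mm(\{\sigma_n\neq\sigma\})\to0$. Moreover $\nabla U_n\to\nabla\sfd_p$ weakly in $L^2$ on the support of $\sigma$. Hence $\bH U_n(W)(\sigma_n)\to\bH\sfd_p(W)(\sigma)$.

The weights $\sigma_n\ct(U_n-6\delta)$ are non-negative and converge boundedly to $\sigma\ct(\sfd_p-5\delta)$. By weak lower semicontinuity of the $L^2$ norm, Proposition \ref{prop:hessU} gives the claim with $\ct(\sfd_p-5\delta)$ in place of $\ct(\sfd_p)$. Let $\delta\downarrow0$.
\end{proof}

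\subsection{From the sectional bound to the Alexandrov condition}

Two probability measures with bounded densities and bounded supports are joined by a unique optimal geodesic plan $\bm\pi$, whose marginals $\mu_t$ again have bounded densities and supports \cite{Rajala,RS}. We call such plans \emph{bounded}. On finite dimensional spaces the next lemma is contained in the main result of \cite{OAI2}, and we use the same method.

\begin{lemma}\label{le:geo}
Let $V\in\cA$ be Lipschitz and let $G$ be bounded and continuous. Assume that $\bH V(W)(\sigma)\leq\int\sigma G|W|^2$ for all $W\in\cV$ and all Lipschitz $\sigma\geq0$ with bounded support. If $\bm\pi$ is a bounded plan, then $\bm\pi$-a.e.\ geodesic $\gamma$ satisfies $(V\circ\gamma)''\leq|\dot\gamma|^2G\circ\gamma$ in the sense of distributions.
\end{lemma}
\begin{proof}
The assumption extends to non-negative $\sigma\in\cA$ by approximation. For $c>0$ let $\mm':=\ee^{cV}\mm$. This does not change $W^{1,2}$ or the gradients, and the new Laplacian is $\Delta'=\Delta+c\la\nabla V,\nabla\cdot\ra$, with domain $D(\Delta)$.

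Let $\phi\geq0$ be in $D(\Delta)\cap L^\infty$ with $\Delta'\phi\in L^\infty$. It is a fixed point of
\[
f\mapsto J_h\big(\phi-h^2\Delta'\phi+h^2c\la\nabla V,\nabla f\ra\big).
\]
By \eqref{eq:res}, for small $h$ this map is a contraction both of $W^{1,2}$ and of the Banach space of bounded Lipschitz functions in $W^{1,2}$. Hence $\phi$ is Lipschitz.

Let $u\in\fsm$. Take $\sigma=\phi\,\ee^{cV}$ and $W=\nabla u$, and combine \eqref{eq:boch} with $c$ times the assumption:
\[
\int\Big(\tfrac12|\nabla u|^2\Delta'\phi+\Delta'u\,\big(\phi\Delta'u+\la\nabla\phi,\nabla u\ra\big)\Big)\d\mm'\geq\int(K-cG)\phi|\nabla u|^2\,\d\mm' .
\]
By density this holds for all $u\in D(\Delta)$. If $\Delta'u\in W^{1,2}$, the second term integrates to $-\int\phi\la\nabla u,\nabla\Delta'u\ra\,\d\mm'$. So $(\X,\sfd,\mm')$ satisfies the Bakry--\'Emery condition with the variable bound $K-cG$.

This space inherits the Sobolev-to-Lipschitz property and the volume growth bound, so it is $\RCD(K-c\sup G,\infty)$ by \cite{AGS15}. On an $\RCD$ space, the Bakry--\'Emery condition with a bounded continuous variable bound implies the curvature-dimension condition with the same bound \cite[Theorem 1.1]{BHS}. Since $\bm\pi$ is unique, this means
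\[
{\rm Ent}_{\mm'}(\mu_t)\leq(1-t){\rm Ent}_{\mm'}(\mu_0)+t\,{\rm Ent}_{\mm'}(\mu_1)-\int\!\!\int_0^1{\rm g}(s,t)\,(K-cG(\gamma_s))|\dot\gamma|^2\,\d s\,\d\bm\pi(\gamma),
\]
where ${\rm g}(s,t):=\min\{s(1-t),t(1-s)\}$. Now ${\rm Ent}_{\mm'}(\mu_t)={\rm Ent}_\mm(\mu_t)-c\int V\,\d\mu_t$. Divide by $c$ and let $c\to\infty$. We get the integral with respect to $\bm\pi$ of the inequality
\[
V(\gamma_t)\geq(1-t)V(\gamma_0)+tV(\gamma_1)-|\dot\gamma|^2\int_0^1{\rm g}(s,t)G(\gamma_s)\,\d s .
\]
The normalized restrictions of $\bm\pi$ to Borel sets, and its restrictions to rational time intervals, are again bounded plans. The claim follows.
\end{proof}

\begin{proof}[Proof of $(ii)\Rightarrow(i)$]
Let $q\in\X$ and $r\in(0,R/2)$. Let $\Phi$ be smooth, with $\Phi'\geq0$ compactly supported in $(0,R)$ and $\Phi'=\sn$ on $[r,R-r]$. The chain rule and Proposition \ref{prop:hessd} give
\begin{align*}
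\bH(\Phi\circ\sfd_q)(W)(\sigma)&=\bH\sfd_q(W)(\sigma\Phi'(\sfd_q))+\int\sigma\Phi''(\sfd_q)\la W,\nabla\sfd_q\ra^2\\
&\leq\int\sigma\max\{\Phi'\ct,\Phi''\}(\sfd_q)\,|W|^2 .
\end{align*}
On $[r,R-r]$ the maximum equals $\sn'=1-\kappa\,{\rm md}$, where ${\rm md}(s):=\int_0^s\sn$. Apply Lemma \ref{le:geo} for a sequence $r\downarrow0$ and a countable dense set of points $q$. By continuity, for any bounded plan almost every geodesic $\gamma$ is \emph{good}, in the sense that for every $q\in\X$ the function $f:={\rm md}\circ\sfd_q\circ\gamma$ satisfies
\[
f''\leq|\dot\gamma|^2(1-\kappa f)\qquad\text{where }0<\sfd_q\circ\gamma<R .
\]
If $q$ lies on $\gamma$, equality holds everywhere. By the maximum principle, every subsegment of a good geodesic contained in $B_R(q)$ then satisfies point-on-side comparison: its points are at least as far from $q$ as the corresponding points of the model triangle.

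This has two standard consequences at scales smaller than $R$ (see \cite[Chapters 6 and 8]{AKP}). First, if $\alpha,\beta$ are good geodesics issuing from $p'$, then $\tilde\measuredangle(p';\alpha_s,\beta_t)$ is non-increasing in $s$ and $t$. So the angle $\measuredangle(\alpha,\beta)$ exists and is at least each of these comparison angles. Second, if $p'$ divides a good geodesic into two parts $\gamma^\pm$, then Alexandrov's lemma gives $\measuredangle(\gamma^+,\alpha)+\measuredangle(\gamma^-,\alpha)\leq\pi$.

Let $p,x,y,z$ be distinct points in a ball of radius $R/10$. For small $\eps$ let $\mu^p,\mu^x,\mu^y,\mu^z$ be the normalized restrictions of $\mm$ to the $\eps$-balls around them. Let $\mu$ be the marginal at time $\eps$ of the bounded plan from $\mu^p$ to $\mu^x$, and consider also the bounded plans from $\mu$ to $\mu^y$ and to $\mu^z$. For $\mu$-a.e.\ $p'$ there are a good geodesic $\gamma$ from $B_\eps(p)$ to some $x'\in B_\eps(x)$ with $\gamma_\eps=p'$, and good geodesics $\alpha,\beta$ from $p'$ to some $y'\in B_\eps(y)$, $z'\in B_\eps(z)$. By the triangle inequality for angles,
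\begin{align*}
&\tilde\measuredangle(p';x',y')+\tilde\measuredangle(p';y',z')+\tilde\measuredangle(p';z',x')\\
&\qquad\leq\measuredangle(\gamma^+,\alpha)+\measuredangle(\alpha,\gamma^-)+\measuredangle(\gamma^-,\beta)+\measuredangle(\beta,\gamma^+)\leq2\pi .
\end{align*}
Letting $\eps\downarrow0$ we obtain \eqref{eq:four}.
\end{proof}

\begin{remark}
The test objects and the divergences in \eqref{eq:R} depend on $\mm$, whereas $(i)$ does not. So the validity of \eqref{eq:sec} is the same for all fully supported measures, even mutually singular ones, which make $(\X,\sfd)$ an $\RCD$ space.
\end{remark}

\begin{remark}
Under the equivalent conditions of Theorem \ref{thm:main} the whole tensor has order zero: for $X,Y,Z,W\in\cV$ there is $C$ such that $|\Rm(X,Y,Z,W)(f)|\leq C\|f\|_\infty$ for all $f\in\cA$. Indeed, each $\cS(X,Y)$ is a positive functional on $\cA$, and by its symmetries $\Rm$ is recovered from the sectional curvatures by polarization.
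\end{remark}

\end{document}
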